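\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools,fullpage}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gam}{\mathsf{\Gamma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{\mathsf{T}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Beta}{Beta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The law of imaginary multiplicative chaos on the circle\\ via Hankel operators}
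\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the law of the imaginary chaos $:e^{i\beta\Gamma}:$ on the unit circle for every $\beta\in(0,1)$. Its total mass is distributed as a power of an exponential variable plus an isotropic planar random walk, whose step lengths are explicit functions of two independent Poisson processes. This is the imaginary counterpart of the Fyodorov--Bouchaud formula. The first term is the naive analytic continuation of that formula, and the walk accounts for the failure of the continuation at negative moments.

More generally, we express the field $\Gamma$ and all Fourier coefficients of the chaos of non-negative order, jointly, through the same Poisson processes and independent uniform phases. The proof uses an ensemble of random Hankel contractions which factorises both under the Schur algorithm and in the action-angle variables of the cubic Szeg\H{o} equation.
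\end{abstract}

\section{Introduction}

Let $\Gamma$ be the centred Gaussian field on the unit circle with covariance $-\log|x-y|$, and let $\mu={:e^{i\beta\Gamma}:}$, $\beta\in(0,1)$, be its imaginary multiplicative chaos. Random distributions of this kind were constructed in \cite{LRV,JSW}. They appear in the scaling limit of the XOR-Ising model, and as the interaction terms of the sine-Gordon model and of imaginary Liouville theory \cite{JSW,UGRS}.

For real chaos the circle is an exactly solvable geometry. Fyodorov and Bouchaud \cite{FB} predicted, and Remy \cite{Remy} proved, that
\begin{equation}\label{eq:FB}
\frac1{2\pi}\int_0^{2\pi}:e^{\gamma\Gamma(e^{i\theta})}:d\theta\ \overset{\rm law}{=}\ \frac{Z^{-\gamma^2/2}}{\Gam(1-\gamma^2/2)},\qquad \gamma\in(0,\sqrt2),
\end{equation}
where $Z$ is a standard exponential variable and $\Gam$ is Euler's function. Chhaibi and Najnudel \cite{CN} then described the whole measure by independent random variables.

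Much less is known about the imaginary total mass $M=\frac1{2\pi}\int\mu\,d\theta$. Aru, Jego and Junnila \cite{AJJ} proved that $M$ has a Schwartz density on $\C$, and studied its positivity in \cite{AJJ2}. They also showed that setting $\gamma=i\beta$ in \eqref{eq:FB}, which gives the correct value of $\E M^n$ for $n\in\N$, gives a wrong value of $\E M^{-1}$ when $\beta$ is close to $1$. The exact results that we know of all concern moments. Fendley, Lesage and Saleur \cite{FLS} used Jack polynomials to write $\E|M|^{2n}$ as an infinite sum over partitions, and in the physics literature the generating series of such sums are related to spectral determinants \cite{DT,BLZ}. Bonnefont, Rajam\"aki and Vargas \cite{BRV} used similar expansions to study the high Fourier coefficients of $\mu$. The Laplace transform $\E e^{-tM}$, which only involves the moments $\E M^n$, is computed in \cite{UGRS}.

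In this paper we identify $M$ as a random variable, and we give a description of the same kind for the whole field.

\subsection{The main result: an imaginary Fyodorov--Bouchaud formula}

Throughout, $g:=\beta^2/2\in(0,1/2)$. Let $Z_1<Z_2<\dots$ and $Z_1'<Z_2'<\dots$ be the points of two independent Poisson processes of unit intensity on $(0,\infty)$, and put
\begin{equation}\label{eq:XY}
X_j=\frac{Z_j^{\,g}}{\Gam(1+g)},\qquad Y_j=(Z'_j)^g,\qquad x_j=X_jY_j,\qquad y_j=X_{j+1}Y_j .
\end{equation}
Then $x_1<y_1<x_2<y_2<\dots$. Define positive numbers
\begin{equation}\label{eq:ell}
\ell_l=X_1\Big(\frac{y_l}{x_l}-1\Big)\prod_{k\ge1,\ k\ne l}\frac{1-y_l/x_k}{1-y_l/y_k},\qquad l\ge1 .
\end{equation}
The product converges because $\sum_k(1/x_k-1/y_k)\le 1/x_1$. Finally, let $\xi_1,\xi_2,\dots$ be uniform on the unit circle and independent of each other and of the Poisson processes.

\begin{theorem}\label{thm:mass}
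For every $\beta\in(0,1)$ we have $\sum_{l\geq1}\ell_l^2<\infty$ almost surely, and
\[
M\ \overset{\rm law}{=}\ X_1+S,\qquad\text{where}\quad S=\sum_{l\ge1}\ell_l\,\xi_l .
\]
\end{theorem}

The variable $X_1$ is the right-hand side of \eqref{eq:FB} at $\gamma=i\beta$. So the analytic continuation of the Fyodorov--Bouchaud law is the starting point of a random walk, and $M$ is the end point.

Theorem \ref{thm:mass} is the case $k=0$ of the next statement, whose precise form is Theorem \ref{thm:main}. We write $\hat\mu(k)$ for the Fourier coefficients of $\mu$ and $\Gamma_+$ for the holomorphic part of $\Gamma$.

\begin{theorem*}
There is a unitary matrix $W\Xi$, built explicitly from the two Poisson processes and from independent uniform phases, such that with $\Xi=\diag(1,\xi_1,\xi_2,\dots)$ and $w=(\sqrt{X_1},\sqrt{\ell_1},\sqrt{\ell_2},\dots)^\tp$ we have, jointly in law,
\[
\sum_{k\ge0}\hat\mu(k)z^k=w^\tp\Xi\,(1-zW\Xi)^{-1}w,\qquad e^{i\beta\Gamma_+(z)}=\frac{\big((1-zW\Xi)^{-1}w\big)_0}{w_0}.
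\]
\end{theorem*}

As $\Gamma_+$ determines $\mu$, this specifies the law of the entire chaos. The theorem provides a coupling; we do not prove that the Poisson processes can be recovered from $\Gamma$.

\subsection{An application to the density and to negative moments}

Theorem \ref{thm:mass} yields a formula for the density found in \cite{AJJ}. It also shows that the continuation of \eqref{eq:FB} fails for all $\beta$, and by how much. Below, $J_0$ is the Bessel function.

\begin{corollary}\label{cor:neg}
Let $\beta\in(0,1)$.
\begin{enumerate}
\item At almost every $z\in\C$, the density of $M$ equals
\[
\frac1{2\pi}\,\E\Big[\int_0^\infty J_0(t|z-X_1|)\prod_{l\ge1}J_0(t\ell_l)\;t\,dt\Big].
\]
\item If $h$ is harmonic on $\C$ and $h(M)$ is integrable, then $\E h(M)=\E h(X_1)$.
\item We have $\E M^{-1}=\E\big[X_1^{-1}\mathbf 1_{\{|S|<X_1\}}\big]$, and
\[
0<\E M^{-1}<\E X_1^{-1}=\frac{\pi g}{\sin \pi g}.
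\]
The upper bound is the value obtained by continuing \eqref{eq:FB}.
\end{enumerate}
\end{corollary}

\begin{proof}
Given the Poisson processes, $S$ is rotation invariant with characteristic function $\prod_l J_0(t\ell_l)$. This decays faster than any power of $t$, so the first claim follows by Fourier inversion, as in Kluyver's classical treatment of the planar random walk. The second claim is the mean value property.

The variable $M^{-1}$ is integrable because the density is bounded \cite{AJJ}. The average of $1/z$ over the circle with centre $X_1$ and radius $|S|$ is $1/X_1$ if $|S|<X_1$, and $0$ if $|S|>X_1$. It remains to see that both events have positive probability. For the first one, replace $(X_j)_{j\ge1}$ by $(X_{j+m-1})_{j\ge1}$. The new law is absolutely continuous with respect to the old one, and for large $m$ the starting point is large while the walk is small, by Lemma \ref{lem:data}. For the second one, note that $\ell_1$ is $X_2-X_1$ times a positive function of $(X_j)_{j\ge2}$ and $(Y_j)_{j\geq1}$. The ratio $X_1/X_2$ is independent of these and can be arbitrarily small, so $\P(\ell_1>X_1)>0$. By symmetry, $|S|\ge\ell_1$ with conditional probability at least $1/2$.
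\end{proof}

\subsection{Other results: a solvable ensemble of Hankel contractions}

The proof rests on an exact statement in finite dimension, Proposition \ref{prop:burke}. We put a determinantal weight on the contractive Hankel matrices of a given rank, and observe that the resulting law factorises in two ways.

First, consider the action-angle variables of G\'erard and Grellier \cite{GG1,GG2}, which were introduced to integrate the cubic Szeg\H{o} equation. In these coordinates the angles are uniform and the singular values are functions of two Poisson processes. Second, one step of the Schur algorithm splits off an independent Beta variable and leaves an ensemble of the same family, much like the Burke property of solvable polymers \cite{Sep}. The Beta variables are the Verblunsky coefficients of Killip and Nenciu \cite{KN}. Building on \cite{CN}, we show that imaginary chaos is the renormalised limit of the associated Blaschke products (Lemma \ref{lem:mart}).

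We also borrow the one-step extension of Hankel contractions from Adamyan, Arov and Krein \cite{AAK}, and the $\ell_l$ are limits of Kerov's transition probabilities for interlacing sequences \cite{Kerov}. To our knowledge, the ensemble and its link with multiplicative chaos are new.

\subsection{Structure of the article}

Section \ref{sec:basic} introduces the objects that enter the main theorem. In Section \ref{sec:main} we state this theorem and reduce it to two propositions, one about the Poisson model and one about the chaos. The first is proved in Sections \ref{sec:hankel} and \ref{sec:est}, which contain the algebra and the estimates respectively. The second is proved in Section \ref{sec:chaos}.

\section{Basic notions and definitions}\label{sec:basic}

\subsection{The field and the chaos}

Let $(\mathcal N_k)_{k\geq1}$ be independent standard complex Gaussians, with $\E|\mathcal N_k|^2=1$, and let $\Gamma_+(z)=\sum_{k\ge1}\mathcal N_kz^k/\sqrt{2k}$ for $z\in\D$. The field $\Gamma$ is the boundary value of $2\Re\Gamma_+$. Put $F=i\beta\Gamma_+$ and, for $t<1$,
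\[
\mu_t(\theta)=(1-t^2)^{-g}\exp\big(F(te^{i\theta})-\overline{F(te^{i\theta})}\big).
\]
Then $\E\mu_t(\theta)=1$ and $\E[\mu_t(\theta)\overline{\mu_{t'}(\theta')}]=|1-tt'e^{i(\theta-\theta')}|^{-2g}$. Since $2g<1$, the Fourier coefficients $\hat\mu_t(k)=\frac1{2\pi}\int\mu_t(\theta)e^{-ik\theta}d\theta$ converge in $L^2$ as $t\to1$. The limits $\hat\mu(k)$ define $\mu$, and $M=\hat\mu(0)$. The usual second moment computation shows that convolution approximations have the same limit.

\subsection{Interlacing sequences}\label{sec:interlace}

Given $0=y_0<x_1<y_1<\dots<x_N<y_N$, define $p_0,\dots,p_N$ by
\begin{equation}\label{eq:G}
G(z)=\frac{\prod_{j=1}^N(z-x_j)}{\prod_{l=0}^N(z-y_l)}=\sum_{l=0}^N\frac{p_l}{z-y_l}.
\end{equation}
The $p_l$ are positive and sum to $1$. Define an $(N+1)\times N$ matrix by
\begin{equation}\label{eq:O}
O_{lj}=\frac{n_j\sqrt{p_l}}{y_l-x_j},\qquad n_j=(-G'(x_j))^{-1/2}.
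\end{equation}
Since $G(x_j)=0$, partial fractions show that the columns of $O$ form an orthonormal basis of the orthogonal complement of the vector $\sqrt p$. They also give
\begin{equation}\label{eq:inv}
O^\tp\diag(y)\,O=\diag(x),\qquad \frac1{zG(z)}=1-\sum_{j=1}^N\frac{n_j^2/x_j}{z-x_j}.
\end{equation}
Neither $p$ nor $O$ changes when all the points are multiplied by the same constant.

\subsection{The Poisson model}\label{sec:model}

We need a family of models indexed by a \emph{level} $m\ge1$. At level $m$ we replace $(X_j)_{j\geq1}$ by $(X_{j+m-1})_{j\geq1}$ in the definitions of $x_j$, $y_j$ and $\ell_l$. Thus
\[
x_j=X_{j+m-1}Y_j,\qquad y_j=X_{j+m}Y_j,
\]
and the prefactor in \eqref{eq:ell} becomes $X_m$. We set $y_0=0$, $\ell_0=X_m$ and $w=(\sqrt{\ell_l})_{l\ge0}$. Let $O=(O_{lj})_{l\ge0,j\ge1}$ be the matrix whose $j$-th column is the unit vector that is a positive multiple of $(w_l/(y_l-x_j))_{l\geq0}$.

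Let $p^N$ and $O^N$ be given by \eqref{eq:G} and \eqref{eq:O} for the first $N$ pairs of points, extended by zeros, and put $\ell^N=X_{N+m}\,p^N$. Then $\ell^N_0=X_m$. For $1\le l\le N$, $\ell^N_l$ is given by \eqref{eq:ell} with the product restricted to $k\le N$. The following lemma is proved in Section \ref{sec:est}.

\begin{lemma}\label{lem:data}
Almost surely the following hold. At each level, $\ell^N\to\ell$ in $\ell^2(\N_0)$, the matrix $O$ is well defined and orthogonal, and $O^N\to O$ entrywise. Moreover, $\sum_{l\ge1}\ell_l^2\to0$ as the level $m$ tends to infinity.
\end{lemma}

Let $(\xi_l)_{l\ge1}$ and $(\zeta_j)_{j\ge1}$ be independent uniform phases, independent of the Poisson processes. Put $\xi_0=1$ and
\[
W=O\diag(\zeta)\,O^\tp,\qquad \Xi=\diag(1,\xi_1,\xi_2,\dots),\qquad \Xi_0=\diag(0,\xi_1,\xi_2,\dots).
\]
Let $\delta_0=(1,0,0,\dots)^\tp$. Since we only know that $\sum_l w_l^4<\infty$, expressions such as $w^\tp\Xi(W\Xi)^kw$ need a definition. Let $\alpha,\alpha'\in\{w,\delta_0\}$ be the two outer vectors. Expanding the matrix product gives a sum $\sum_{\pi\in\mathcal P}\omega_\pi\chi_\pi$ over a set $\mathcal P$ of paths $\pi=(l_0,j_1,l_1,\dots,j_k,l_k)$ of a fixed length, where
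\[
\omega_\pi=\alpha_{l_0}\Big(\prod_{i=1}^kO_{l_{i-1}j_i}O_{l_ij_i}\Big)\alpha'_{l_k},\qquad \chi_\pi=\xi_{l_0}\cdots\xi_{l_k}\,\zeta_{j_1}\cdots\zeta_{j_k}.
\]
Distinct monomials are orthonormal, and each monomial comes from at most $(k+1)!\,k!$ paths. Hence, for arbitrary deterministic coefficients $\omega_\pi$,
\begin{equation}\label{eq:paths}
\E\Big|\sum_{\pi\in\mathcal P}\omega_\pi\chi_\pi\Big|^2\le(k+1)!\,k!\sum_{\pi\in\mathcal P}\omega_\pi^2 .
\end{equation}
The matrix $P=(O_{lj}^2)$ is doubly stochastic, and so it is a contraction on $\ell^2$. Writing $\alpha^2$ for the entrywise square, the sum over all paths satisfies
\begin{equation}\label{eq:paths2}
\sum_\pi\omega_\pi^2=(\alpha^2)^\tp(PP^\tp)^k\alpha'^2\le\|\alpha^2\|_2\,\|\alpha'^2\|_2<\infty .
\end{equation}
Thus, given the Poisson processes, the sum over paths converges unconditionally in $L^2$. We take this as the definition.

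\subsection{States}\label{sec:states}

A \emph{state} is a quadruple $\sigma=(R,f,A,r)$, where $R>0$ and $f,A,r$ are formal power series in $z$ with $A(0)=1$. States converge if $R$ and all the coefficients converge. For $a\in\D$ define
\begin{equation}\label{eq:T}
T_a\sigma=\Big((1-|a|^2)R,\ \ \frac{\bar a+zf}{1+azf},\ \ \frac{A}{1+azf},\ \ \frac1z\Big[r+\frac{aRA^2}{1+azf}\Big]_{>0}\Big),
\end{equation}
where $[\,\cdot\,]_{>0}$ removes the constant term. This map is continuous. It commutes with \emph{rescaling} by $\nu>0$, by which we mean multiplying $R$ and $r$ by $\nu$. We set $\nu_n=n^g/\Gam(1+g)$.

We let $\Q_m$ be the law of the state defined in the Poisson model at level $m$ by $R=w_0^2$ and
\begin{equation}\label{eq:state}
f=-\sum_{k\ge0}z^k\delta_0^\tp(W\Xi_0)^kW\delta_0,\quad
A=\frac1{w_0}\sum_{k\ge0}z^k\delta_0^\tp(W\Xi_0)^kw,\quad
r=\sum_{k\ge0}z^kw^\tp\Xi_0(W\Xi_0)^kw .
\end{equation}
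Finally, $a_1,a_2,\dots$ will denote independent points of $\D$, where $a_k$ has density proportional to $(1-|a|^2)^{k/g-1}$.

\section{The law of imaginary chaos}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $\beta\in(0,1)$. The field $\Gamma$ and the Poisson model at level $1$ can be coupled so that almost surely
\[
\hat\mu(k)=w^\tp\Xi(W\Xi)^kw\quad\text{for all }k\ge0,\qquad
e^{i\beta\Gamma_+(z)}=\frac1{w_0}\sum_{k\ge0}z^k\,\delta_0^\tp(W\Xi)^kw .
\]
\end{theorem}

For example, $\hat\mu(0)=\sum_{l\ge0}\ell_l\xi_l$, which is Theorem \ref{thm:mass}, and $\hat\mu(1)=\sum_j\zeta_j(\sum_lO_{lj}w_l\xi_l)^2$.

The proof compares two solutions of the recursion \eqref{eq:T}. The first comes from the Poisson model.

\begin{proposition}\label{prop:poisson}
The laws $\Q_m$ have the following properties.
\begin{enumerate}
\item[(a)] If $\sigma$ has law $\Q_{m+1}$ and is independent of $a_m$, then $T_{a_m}\sigma$ has law $\Q_m$.
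\item[(b)] $\Q_m$ has a density with respect to $\Q_1$, proportional to $R^{(m-1)/g}$.
\item[(c)] Under $\Q_m$, as $m\to\infty$, the variable $R/\nu_m-1$ and each coefficient of $r$ and of $A-1$ tend to $0$ in probability.
\item[(d)] The state \eqref{eq:state} satisfies
\[
r+\frac{RA^2}{1+zf}=\sum_{k\ge0}z^kw^\tp\Xi(W\Xi)^kw,\qquad \frac A{1+zf}=\frac1{w_0}\sum_{k\ge0}z^k\delta_0^\tp(W\Xi)^kw .
\]
\end{enumerate}
\end{proposition}

The second is obtained by iterating the recursion from a trivial state.

\begin{proposition}\label{prop:chaos}
As $n\to\infty$, the state $T_{a_1}\cdots T_{a_n}(\nu_n,0,1,0)$ converges in probability to a state $\sigma^*=(R^*,f,A^*,r^*)$. Moreover, there is a field distributed as $\Gamma$, and measurable with respect to $(a_k)$, whose imaginary chaos $\mu$ satisfies
\[
r^*+\frac{R^*(A^*)^2}{1+zf}=\sum_{k\ge0}\hat\mu(k)z^k,\qquad \frac{A^*}{1+zf}=e^{i\beta\Gamma_+(z)} .
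\]
\end{proposition}

A solution of \eqref{eq:T} could in principle carry extra randomness that enters from $m=\infty$. Properties (b) and (c) rule this out.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (d) and Proposition \ref{prop:chaos}, it is enough to show that $\sigma^*$ has law $\Q_1$. By (a) and Kolmogorov's extension theorem, there are states $\sigma_m=(R_m,f_m,A_m,r_m)$ of law $\Q_m$ such that, for each $m$,
\[
\sigma_m=T_{a_m}\sigma_{m+1},\qquad\text{and}\quad a_1,\dots,a_m,\sigma_{m+1}\text{ are independent}.
\]
We will prove that $\sigma_1=\sigma^*$ almost surely.

\emph{Step 1: the component $f$.} The recursion for $f_m$ is the Schur algorithm. So $f_m$ and the sequence $(a_k)_{k\ge m}$ determine each other, by the same rule for every $m$. In particular $\sigma^*$ is a measurable function $\sigma^*(f_1)$ of $f_1$, and its second component is $f_1$. Convergence in probability survives an absolutely continuous change of measure. Hence, by (b), $\sigma^*(f_m)$ is the limit in probability of $T_{a_m}\cdots T_{a_{m+n-1}}(\nu_n,0,1,0)$. Since $\nu_{n+1}/\nu_n\to1$, we get
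\[
\sigma^*(f_m)=T_{a_m}\sigma^*(f_{m+1}).
\]

\emph{Step 2: the component $R$.} We have $R_1=R_{m}\prod_{k<m}(1-|a_k|^2)$. Letting $m\to\infty$ and using (c) gives $R_1=R^*(f_1)$. By (b), $R_m=R^*(f_m)$ for all $m$, and the density of $\Q_m$ with respect to $\Q_1$ is a function of $f$ alone.

\emph{Step 3: the component $A$.} Fix $j\ge1$, let $\kappa(\sigma)$ be the coefficient of $z^j$ in $\log A$, and put
\[
\Delta(\sigma)=\kappa(\sigma)-\kappa(\sigma^*(f)).
\]
By \eqref{eq:T}, $\Delta(\sigma_1)=\Delta(\sigma_m)$. So $\Delta(\sigma_1)$ is independent of $(a_1,\dots,a_{m-1})$ for every $m$, and therefore of $f_1$. By Step 2, it follows that under every $\Q_m$ the variable $\Delta$ is independent of $f$ and has the same law as under $\Q_1$.

The substitution $a_k\mapsto e^{ik\varphi}a_k$ preserves the law of the $a_k$ and changes $A^*(z)$ into $A^*(e^{-i\varphi}z)$. Taking $\varphi=\pi/j$, we see that $\kappa(\sigma^*(f))$ has a symmetric law under $\Q_m$. Let $\phi_m$ be its characteristic function, which is real, and let $\phi$ be that of $\Delta$. By (c), $\kappa(\sigma)=\Delta+\kappa(\sigma^*(f))$ tends to $0$ in $\Q_m$-probability, so $\phi\,\phi_m\to1$ pointwise. Thus $\phi$ takes only the values $\pm1$. By continuity $\phi\equiv1$, that is, $\Delta=0$. We conclude that $A_m=A^*(f_m)$ for all $m$.

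\emph{Step 4: the component $r$.} Now let $\kappa(\sigma)$ be the coefficient of $z^j$ in $r$, $j\ge0$, and define $\Delta$ as before. The other three components agree, so \eqref{eq:T} shows that $\Delta(\sigma_1)$ is the coefficient of $z^{j+m-1}$ in $r_m-r^*(f_m)$. It is a function of $\sigma_m$ for every $m$, and so it is again independent of $f_1$. The substitution $a_k\mapsto-a_k$ changes the sign of $r^*$. The argument of Step 3 now gives $\Delta=0$.
\end{proof}

\section{Hankel contractions of finite rank}\label{sec:hankel}

\subsection{Extensions and the Schur algorithm}

Let $c=(c_1,c_2,\dots)$ be an exponentially decaying complex sequence. On $\ell^2(\N_0)$, with left shift $\mathsf S$, consider
\[
u=(c_1,c_2,\dots)^\tp,\qquad H=(c_{1+i+j})_{i,j\ge0},\qquad K=(c_{2+i+j})_{i,j\ge0}.
\]
Then $u=H\delta_0$, $K=\mathsf SH=H\mathsf S^*$ and $HH^*=KK^*+uu^*$. We call $c$ \emph{admissible} if $\|H\|<1$. In that case we put
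\[
\rho=1-u^*(1-KK^*)^{-1}u=\frac{\det(1-HH^*)}{\det(1-KK^*)},\qquad c_*=-u^\tp(1-K^*K)^{-1}K^*u .
\]

We recall the one-step extension of \cite{AAK}. Add an entry $c_0$ and let $H_0=(c_{i+j})_{i,j\ge0}$. As $H_0H_0^*-HH^*$ has rank at most one, $H_0$ has at most one singular value in $[1,\infty)$. So $\|H_0\|=1$ if and only if $H_0\bar\eta=\lambda\eta$ for some $\eta\ne0$ and $|\lambda|=1$. Since $\|K\|<1$, we must have $\eta_0\neq0$, and we normalise $\eta=(1,q)$. The equation then reads $u+K\bar q=\lambda q$ and $c_0+u^\tp\bar q=\lambda$. Its solution is
\begin{equation}\label{eq:q}
q=(1-KK^*)^{-1}(\bar\lambda u+K\bar u),\qquad c_0=c_*+\rho\lambda .
\end{equation}
The function $c_0\mapsto\|H_0\|$ is convex and tends to infinity. Hence the admissible extensions of $c$ are exactly
\[
a\star c:=(c_*+\rho a,\ c_1,\ c_2,\dots),\qquad a\in\D .
\]
For $|\lambda|=1$, take $c_0$ and $\eta=(1,q)$ from \eqref{eq:q}. Define $c_{-1},c_{-2},\dots$ recursively by
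\begin{equation}\label{eq:ext}
\sum_{j\ge0}c_{j-k}\,\bar\eta_j=0\quad(k\ge1),\qquad\text{and put}\quad h_\lambda(z)=\sum_{k\ge0}c_{-k}z^k .
\end{equation}

\begin{lemma}\label{lem:schur}
For each admissible $c$ there is a unique state $\sigma(c)=(\rho,f,A,r)$ such that
\begin{equation}\label{eq:hl}
h_\lambda=r+\frac{\lambda\rho A^2}{1+\lambda zf}\qquad\text{for all }|\lambda|=1 .
\end{equation}
Moreover, $\sigma(a\star c)=T_a\sigma(c)$ for all $a\in\D$.
\end{lemma}

\begin{proof}
The coefficients of $\lambda^0,\lambda^1,\lambda^2$ in \eqref{eq:hl} determine $r,A,f$, which gives uniqueness.

Suppose first that $c_k=0$ for $k>n$. For $b_1,\dots,b_n\in\D$ put
\begin{equation}\label{eq:transfer}
\mathcal M(b)=\begin{pmatrix}z&b\\ \bar bz&1\end{pmatrix},\qquad \mathcal M=\mathcal M(b_n)\cdots\mathcal M(b_1).
\end{equation}
For a constant $|\lambda|\le1$, the function $B_\lambda=(\mathcal M_{11}\lambda+\mathcal M_{12})/(\mathcal M_{21}\lambda+\mathcal M_{22})$ has Schur parameters $b_n,\dots,b_1,\lambda$. Schur's theorem (see \cite[Chapter 1]{Simon}) says that the first $n$ Taylor coefficients of $B_\lambda$ depend only on $(b_k)$. It also says that this gives a bijection from $\D^n$ onto the set of $n$-tuples whose triangular Toeplitz matrix has norm less than $1$. Up to the order of its rows, the nonzero block of $H$ is the triangular Toeplitz matrix of $(c_n,\dots,c_1)$. So there is a unique choice of $(b_k)$ for which $U_\lambda=z^{-n}B_\lambda$ satisfies $\hat U_\lambda(-k)=c_k$ for all $k\ge1$.

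Put $\rho'=\prod_k(1-|b_k|^2)$, $A=1/\mathcal M_{22}$ and $zf=\mathcal M_{21}/\mathcal M_{22}$. Since $\det\mathcal M=z^n\rho'$,
\begin{equation}\label{eq:U}
U_\lambda=U_0+\frac{\lambda\rho'A^2}{1+\lambda zf}.
\end{equation}
By Schur's theorem with $n+1$ parameters, the admissible values of $c_0$ are $\hat U_0(0)+\rho'a$, $a\in\D$. Hence $\rho'=\rho$ and $\hat U_0(0)=c_*$, and $a\star c$ corresponds to the matrix $\mathcal M\mathcal M(a)$.

For $|\lambda|=1$ the function $U_\lambda$ is unimodular on the circle, so the matrix $(\hat U_\lambda(-i-j))_{i\in\mathbb Z,j\ge0}$ is an isometry. Its rows $i\ge0$ form $H_0$, and $\|H_0\bar\eta\|=\|\eta\|$. Therefore its rows $i<0$ annihilate $\bar\eta$, which is the recursion \eqref{eq:ext}. So $h_\lambda$ is the part of $U_\lambda$ with non-negative frequencies, and \eqref{eq:U} gives \eqref{eq:hl}. Replacing $\mathcal M$ by $\mathcal M\mathcal M(a)$ replaces $U_0$ by $z^{-1}U_a$, and transforms $\rho,f,A$ as in \eqref{eq:T}. This proves the lemma for finite sequences.

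By \eqref{eq:q} and \eqref{eq:ext}, the quantities $\rho$, $c_*$ and the coefficients of $h_\lambda$ are continuous functions of $H$ in operator norm, uniformly in $\lambda$. The general case follows by truncating $c$.
\end{proof}

\subsection{Action-angle variables}

Let $d\in\{2N-1,2N\}$ and let $\mathcal V(d)$ be the set of decaying sequences $c$ with $\operatorname{rank}H+\operatorname{rank}K=d$. By Kronecker's theorem, $c\in\mathcal V(d)$ exactly when $\sum_{k\geq0}c_{k+1}z^k$ is a reduced ratio of polynomials, with no pole in $\overline\D$, and with the following degrees. For even $d$ the numerator has degree at most $N-1$ and the denominator degree $N$. For odd $d$ the numerator has degree $N-1$ and the denominator degree at most $N-1$. This is a complex manifold of dimension $d$. Let $\vol_d$ be the volume of the symplectic form $\sum_kd\Re c_k\wedge d\Im c_k$ on it.

The range $\mathcal E$ of $H$ has dimension $N$. It contains $u$ and the range of $K$, and it is invariant under $\mathsf S$. Call $c$ \emph{generic} if the eigenvalues $s_j^2$ of $HH^*$ and $t_l^2$ of $KK^*$ on $\mathcal E$ satisfy
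\[
s_1>t_1>s_2>\dots>s_N>t_N\ge0 .
\]
Here $t_N=0$ exactly when $d$ is odd. Choose unit eigenvectors $e_j$ and $e_l'$ with $v_j:=e_j^*u>0$ and $v_l':=(e_l')^*u>0$. As $H$ and $K$ are symmetric, there are phases $\zeta_j,\xi_l$ such that
\begin{equation}\label{eq:takagi}
H=-\sum_{j=1}^Ns_j\zeta_j\,e_je_j^\tp,\qquad K=-\sum_{l=1}^Nt_l\bar\xi_l\,e_l'(e_l')^\tp .
\end{equation}
When $d$ is odd, $t_N$ and $\xi_N$ are left out of the coordinates below.

\begin{theorem}[G\'erard--Grellier]\label{thm:GG}
Generic sequences have full measure in $\mathcal V(d)$. The map $c\mapsto(s,t,\zeta,\xi)$ is a bijection from them onto the product of the cone $\{s_1>t_1>\dots>0\}\subset\mathbb R^d$ and a $d$-dimensional torus. In these coordinates $\vol_d$ is a constant multiple of $\prod_jd(s_j^2)\,d\arg\zeta_j\prod_ld(t_l^2)\,d\arg\xi_l$.
\end{theorem}

See \cite[Theorem 1.1]{GG1} for even $d$, and \cite[Introduction and Chapter 7]{GG2} in general. Our angles differ from theirs only by signs and constant shifts.

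We now compute the state of $c$ in these coordinates. In the next lemma, $s,t,x,y,\zeta,\xi$ also denote the corresponding $N\times N$ diagonal matrices.

\begin{lemma}\label{lem:formula}
Let $c\in\mathcal V(d)$ be generic and admissible. Let $p$ and $O$ be associated as in Section \ref{sec:interlace} with the points $x_j=1-s_j^2$ and $y_l=1-t_l^2$. Put
\[
w=\sqrt p,\qquad W=Os^{-1}\zeta O^\tp,\qquad D_\lambda=\diag(\lambda,t_1\xi_1,\dots,t_N\xi_N).
\]
Then $\rho=p_0$, and for $|\lambda|=1$,
\begin{equation}\label{eq:formula}
c_{-k}=w^\tp D_\lambda(WD_\lambda)^kw,\qquad k\ge0 .
\end{equation}
Consequently $\sigma(c)$ is given by \eqref{eq:state} with $D_0$ in place of $\Xi_0$, and it satisfies the identities of Proposition \ref{prop:poisson}(d) with $D_1$ in place of $\Xi$.
\end{lemma}

\begin{proof}
On $\mathcal E$ we have $1-KK^*=(1-HH^*)+uu^*$. The determinant formula for rank-one perturbations gives
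\[
zG(z)=1+\sum_{l\geq1}\frac{v_l'^2}{z-y_l},\qquad \frac1{zG(z)}=1-\sum_j\frac{v_j^2}{z-x_j}.
\]
Hence $p_0=\rho$, $v_l'^2=y_lp_l$ and $n_j^2=x_jv_j^2$. The matrix $V_{lj}=(e_l')^*e_j$ satisfies $yV-Vx=v'v^\tp$. It is therefore real orthogonal, and $O_{lj}=\sqrt{x_j/y_l}\,V_{lj}$ for $l\ge1$.

We work in the basis $(e_j)$ of $\mathcal E$ and write $D=D_\lambda$. From \eqref{eq:takagi}, $e_j=-s_j^{-1}\bar\zeta_jH\bar e_j$. Since $\mathsf SH=K$ and $\delta_0^\tp H=u^\tp$, this gives for $\psi\in\mathcal E$
\[
\mathsf S\psi=V^\tp t\bar\xi Vs^{-1}\bar\zeta\,\psi,\qquad \delta_0^\tp\psi=-v^\tp s^{-1}\bar\zeta\,\psi .
\]
We shall use repeatedly that the entry of $\bar\lambda-\bar D$ with index $0$ vanishes, and that $O^\tp w=0$. By \eqref{eq:q},
\[
q=V^\tp y^{-1}(\bar\lambda-t\bar\xi)v'=x^{-1/2}O^\tp(\bar\lambda-\bar D)w=-x^{-1/2}O^\tp\bar Dw .
\]
Also $\bar c_0=\bar\lambda-u^*q=\bar\lambda-w^\tp(\bar\lambda-\bar D)w=w^\tp\bar Dw$, which is the case $k=0$.

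For $\psi\in\ell^2$ let $\mathcal L_k\psi=\sum_{j\ge0}\bar c_{j-k}\psi_j$ and $\Lambda\psi=\mathsf S\psi-(\delta_0^\tp\psi)q$. Then $\mathcal L_0\eta=\bar\lambda$, and $\mathcal L_k\eta=0$ for $k\ge1$. Subtracting $(\delta_0^\tp\psi)\eta$ from $\psi$, we find
\[
\mathcal L_k=\mathcal L_{k-1}\Lambda\quad(k\ge1),\qquad \mathcal L_0=\bar\lambda\delta_0^\tp+u^*\Lambda .
\]
Thus $\bar c_{-k}=\mathcal L_k\delta_0=-\mathcal L_0\Lambda^{k-1}q$ for $k\geq1$. On $\mathcal E$, using $v'v^\tp=yV-Vx$,
\[
\Lambda=\big[V^\tp t\bar\xi V+qv^\tp\big]s^{-1}\bar\zeta=\big[\bar\lambda-V^\tp y^{-1}(\bar\lambda-t\bar\xi)Vx\big]s^{-1}\bar\zeta=x^{-1/2}O^\tp\bar DO\,x^{1/2}s^{-1}\bar\zeta .
\]
The entries of $Ox^{-1/2}v$ with $l\ge1$ are the $w_l$. So on $\mathcal E$,
\[
\mathcal L_0=-(Ox^{-1/2}v)^\tp(\bar\lambda-\bar D)O\,x^{1/2}s^{-1}\bar\zeta=w^\tp\bar DO\,x^{1/2}s^{-1}\bar\zeta .
\]
Multiplying these expressions and taking complex conjugates gives \eqref{eq:formula}.

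Finally, let $r,A,f$ be defined by \eqref{eq:state} with $D_0$ in place of $\Xi_0$. Insert $D_\lambda=D_0+\lambda\delta_0\delta_0^\tp$ in $\sum_kz^kw^\tp D_\lambda(WD_\lambda)^kw$, and cut each term at the factors $\delta_0\delta_0^\tp$. Terms without such a factor sum to $r$. In the others, each inner piece sums to $-zf$ and, since $W$ is symmetric, each of the two outer pieces sums to $w_0A$. This is \eqref{eq:hl}. The second identity in (d) is obtained in the same way.
\end{proof}

\subsection{The ensemble}

For $m\ge1$, let $\P_{m,d}$ be the probability measure on admissible sequences in $\mathcal V(d)$ that is proportional to
\begin{equation}\label{eq:ensemble}
\det(1-HH^*)^{1/g-2}\;\rho^{\,(m-1)/g+1}\;d\vol_d .
\end{equation}
The proof below shows that this measure is finite.

\begin{proposition}\label{prop:burke}
\leavevmode
\begin{enumerate}
\item Under $\P_{m,d}$ the phases $\zeta_j,\xi_l$ are uniform and independent of each other and of $(s,t)$. The family $(1-s_j^2,1-t_j^2)_{j\le N}$ has the law of $(x_j/\tau_d,\,y_j/\tau_d)_{j\le N}$. Here $x_j,y_j$ are the points of the Poisson model at level $m$, $\tau_{2N-1}=y_N$ and $\tau_{2N}=x_{N+1}$.
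\item If $c$ has law $\P_{m+1,2N}$ and is independent of $a_m$, then $a_m\star c$ has law $\P_{m,2N+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\tilde x_j=1-s_j^2$ and $\tilde y_j=1-t_j^2$. By Theorem \ref{thm:GG}, the measure \eqref{eq:ensemble} is the product of the uniform measure on the phases and
\[
\prod_j\tilde x_j^{\,m/g}\,\frac{d\tilde x_j}{\tilde x_j}\ \prod_j\tilde y_j^{\,-(m-1)/g}\,\frac{d\tilde y_j}{\tilde y_j}
\]
on the ordered simplex $0<\tilde x_1<\tilde y_1<\dots<1$ of dimension $d$. Take as new variables the $d$ ratios of consecutive points, with $1$ as the last point. They are independent, with
\[
\tilde x_j/\tilde y_j\sim\Beta\big((j+m-1)/g,\,1\big),\qquad \tilde y_j/\tilde x_{j+1}\sim\Beta(j/g,\,1).
\]
The ratios $Z_k/Z_{k+1}$ are independent with laws $\Beta(k,1)$. So these are also the laws of $x_j/y_j=(Z_{j+m-1}/Z_{j+m})^g$ and $y_j/x_{j+1}=(Z_j'/Z'_{j+1})^g$, which proves the first claim.

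By the description in terms of rational functions, $(c_0,c)\mapsto(c_0,c_1,\dots)$ identifies $\C\times\mathcal V(2N)$ with $\mathcal V(2N+1)$ up to null sets. The symplectic form splits under this map. Writing $c_0=c_*+\rho(c)a$, we get
\[
d\vol_{2N+1}=d^2c_0\,d\vol_{2N}=\rho(c)^2\,d^2a\,d\vol_{2N}.
\]
By Lemma \ref{lem:schur}, $\rho(a\star c)=(1-|a|^2)\rho(c)$. By the definition of $\rho$, the determinant in \eqref{eq:ensemble} for $a\star c$ is $\rho(a\star c)$ times the one for $c$. Therefore $\P_{m,2N+1}$ is proportional to
\[
(1-|a|^2)^{m/g-1}\,d^2a\ \cdot\ \det(1-HH^*)^{1/g-2}\rho(c)^{m/g+1}\,d\vol_{2N}(c),
\]
which is the second claim.
\end{proof}

\section{Estimates for the Poisson model}\label{sec:est}

\subsection{The step lengths}

\begin{lemma}\label{lem:steps}
Almost surely, for every $\eps>0$ there is $C<\infty$ such that at all levels $m$ and for all $1\le l\le N$,
\[
\ell_l^N\le C\,(l+m)^{g-1+\eps}\Big(1+\frac l{N-l+1}\Big)^{1/2}.
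\]
\end{lemma}

\begin{proof}
Fix small $\eps,\delta>0$ and put $q=l+m$. We prove the bound with $3\eps+O(\delta)$ in place of $\eps$. The constants in $O(\delta)$ are absolute, while $C$ may depend on $\eps$, $\delta$ and the sample.

The factors with $k>l$ in \eqref{eq:ell} are less than $1$. Hence $\ell_l^N\le\ell_l^l\le X_q-X_m$. In particular we may assume that $q$ is large. Almost surely $Z_{k+1}-Z_k\le C\log(k+1)$ for all $k$. So if $l\le q^{2\eps}$, then $\ell^N_l\le Cq^{g-1+3\eps}$.

Assume now that $l>q^{2\eps}$, and set $n_0=\lceil q^\eps\rceil$, $n=\lfloor\delta l\rfloor$ and $n'=\min(n,N-l)$. Call the intervals $(\log x_k,\log y_k)$ \emph{black} and the intervals $(\log y_k,\log x_{k+1})$ \emph{white}. Let $U_i^\pm$ and $V_i^\pm$ be the total black and white lengths between $\log y_l$ and $\log y_{l\pm i}$. Then
\[
U_i^\pm=g\,|\log(Z_{q\pm i}/Z_q)|,\qquad V_i^\pm=g\,|\log(Z'_{l\pm i}/Z'_l)| .
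\]
For given $q$ there are $O(q^2)$ pairs $(l,i)$ with $n_0\le i\le n$. By Cram\'er's bound and the Borel--Cantelli lemma, for large $q$ all of them satisfy
\begin{equation}\label{eq:LLN}
U_i^\pm=\frac{gi}q(1+O(\delta)),\qquad V_i^\pm=\frac{gi}l(1+O(\delta)).
\end{equation}
Thus the black proportion near $\log y_l$ is close to $\vartheta:=l/(l+q)\le1/2$. Put $L_i^\pm=U_i^\pm+V_i^\pm$.

From \eqref{eq:G},
\[
p_l^N=\prod_{k=1}^l\frac{y_l-x_k}{y_l-y_{k-1}}\ \prod_{k=l+1}^N\frac{x_k-y_l}{y_k-y_l},
\]
and all the factors lie in $(0,1)$. We discard those with $k\le l-n$. Those with $k>l+n'$ are at most $x_k/y_k$, so their product times $X_{N+m}$ is at most $X_{q+n'}\le Cq^g$. For the remaining factors we use that, for $0<b<b'$,
\[
\frac{e^b-1}{e^{b'}-1}\le\frac b{b'},\qquad \frac{1-e^{-b}}{1-e^{-b'}}\le e^{b'-b}\frac b{b'} .
\]
The exponentials $e^{b'-b}$ multiply to $\exp(V_n^-)\le C$. We obtain
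\[
\ell_l^N\le Cq^g\exp\Big(-\int_{E^-}\frac{dt}t-\int_{E^+}\frac{dt}t\Big).
\]
Here $E^-$ is the set of $t\in(0,L_n^-)$ for which $\log y_l-t$ is white, and $E^+$ is the set of $t\in(0,L_{n'}^+)$ for which $\log y_l+t$ is black.

For any $E\subset(0,L)$ we have $\int_Edt/t\ge\int_0^L|E\cap(0,t)|\,t^{-2}dt$. By \eqref{eq:LLN},
\begin{align*}
|E^+\cap(0,t)|&\ge(\vartheta-O(\delta))\,t &&\text{for }L^+_{n_0}\le t\le L^+_{n'},\\
|E^-\cap(0,t)|&\ge(1-\vartheta-O(\delta))\,t &&\text{for }L^-_{n_0}\le t\le L^-_{n}.
\end{align*}
For $U^-_{n_0}\le t\le L^-_{n_0}$ we use $|E^-\cap(0,t)|\ge t-U^-_{n_0}$, which contributes at least $\log(1/\vartheta)-C$ to the integral. Altogether,
\[
\ell_l^N\le Cq^{g+O(\delta)}\,\vartheta\,\Big(\frac{n_0}n\Big)^{1-\vartheta}\Big(\frac{n_0}{n'\vee n_0}\Big)^{\vartheta}
=Cq^{g+O(\delta)}\,\frac{\vartheta n_0}n\Big(\frac n{n'\vee n_0}\Big)^{\vartheta}.
\]
Since $\vartheta/n\le C/q$ and $\vartheta\le1/2$, the lemma follows.
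\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:data}]
Choose $\eps$ with $2g+2\eps<1$. This is where we need $\beta<1$. By Lemma \ref{lem:steps},
\[
\sum_{l=L}^N(\ell_l^N)^2\le C\sum_{l\ge L}(l+m)^{2g-2+2\eps}+CN^{2g-1+2\eps}\log(N+1) .
\]
As $\ell_l^N\to\ell_l$ for each $l$, we get convergence in $\ell^2$, and $\sum_{l\ge1}\ell_l^2\le Cm^{2g-1+2\eps}$.

Now fix $m$. For $t>0$, formula \eqref{eq:G} at $z=-t$ gives
\[
\Theta_N(t):=\sum_{l=0}^N\frac{t\,\ell^N_l}{t+y_l}=X_m\prod_{k=1}^N\frac{1+t/x_k}{1+t/y_k}.
\]
This increases in $N$ to a finite limit $\Theta(t)$. Since $\Theta_N(\infty)=X_{N+m}$, we have $\Theta(t)\to\infty$ as $t\to\infty$.

For fixed $j$ and large $L$, we have $\sum_{l>L}\ell_l^N(y_l-x_j)^{-2}\le C\,\Theta(1)/y_L$, uniformly in $N$. So each column of $O$ is well defined and is the $\ell^2$-limit of the corresponding column of $O^N$. In particular $O$ is an isometry.

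For the rows, let $t\ge2y_l$. By \eqref{eq:O}, and by \eqref{eq:inv} at $z=-t$,
\[
\sum_{j:\,x_j\ge t}(O^N_{lj})^2\le8p_l^N\sum_{j=1}^N\frac{n_j^2}{x_j(x_j+t)}\le\frac{8\,\ell^N_l}{\Theta_N(t)} .
\]
The right-hand side tends to $0$ when $N\to\infty$ and then $t\to\infty$. Row $l$ of $O^N$ has squared norm $1-p_l^N$, which tends to $1$. Hence the rows of $O$ are unit vectors, and the projection $OO^\tp$ is the identity.
\end{proof}

\subsection{The limit of infinite rank -- proof of Proposition \ref{prop:poisson}}

Realise all the ensembles $\P_{m,d}$ with the Poisson processes and phases of Section \ref{sec:model}, as Proposition \ref{prop:burke} allows. Let $\sigma^d$ be the corresponding state rescaled by $\nu_N$, where $N=\lceil d/2\rceil$. We claim that, as $d\to\infty$, $\sigma^d$ converges in probability to the state \eqref{eq:state}.

Since $\nu_N/X_{N+m}\to1$, we may rescale by $X_{N+m}$ instead. This replaces the vector $w$ of Lemma \ref{lem:formula} by $\sqrt{\ell^N}$. Condition on the Poisson processes. Put $\tilde t=\diag(1,t_1,\dots,t_N)$ and $\tilde O^N=\tilde t\,O^Ns^{-1}$. The first identity in \eqref{eq:inv} gives $(O^N)^\tp\tilde t^{\,2}O^N=s^2$, so $\tilde O^N$ has orthonormal columns. Since $\tau_d\to\infty$, each $s_j$ and each $t_l$ tends to $1$. Hence $\tilde O^N\to O$ entrywise.

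In the formulas of Lemma \ref{lem:formula}, move each factor $\tilde t$ next to the following $W$, and use $\tilde tW=\tilde O^N\zeta(O^N)^\tp$ and $\delta_0^\tp=\delta_0^\tp\tilde t$. Every coefficient then becomes a sum $\sum_{\pi\in\mathcal P}\omega^d_\pi\chi_\pi$ over the same set of paths as in the limit, with
\[
\omega^d_\pi=\alpha^N_{l_0}\Big(\prod_{i=1}^k\tilde O^N_{l_{i-1}j_i}O^N_{l_ij_i}\Big)\tilde t_{l_k}\,\alpha'^N_{l_k},\qquad \alpha^N,\alpha'^N\in\{\sqrt{\ell^N},\delta_0\}.
\]
Clearly $\omega_\pi^d\to\omega_\pi$ for each path.

Let $P_N$ and $\tilde P_N$ be the entrywise squares of $O^N$ and $\tilde O^N$. They are doubly substochastic and converge entrywise to the doubly stochastic matrix $P$. By Scheff\'e's lemma, their rows and columns converge in $\ell^1$. As they are contractions on $\ell^2$, they and their transposes converge strongly. With Lemma \ref{lem:data} and \eqref{eq:paths2}, this gives
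\[
\sum_\pi(\omega^d_\pi)^2\le\big((\alpha^N)^2\big)^\tp(\tilde P_NP_N^\tp)^k(\alpha'^N)^2\longrightarrow\sum_\pi\omega_\pi^2 .
\]
Together with pointwise convergence, this implies that $\omega^d\to\omega$ in $\ell^2$. The claim now follows from \eqref{eq:paths}.

The same argument applies with $D_1$ and $\Xi$ in place of $D_0$ and $\Xi_0$. So (d) follows from Lemma \ref{lem:formula}.

For (a), let $c$ have law $\P_{m+1,2N}$. By Lemma \ref{lem:schur} and Proposition \ref{prop:burke}, $T_{a_m}\sigma(c)$ is the state of a sequence with law $\P_{m,2N+1}$. Rescale by $\nu_N$ and let $N\to\infty$.

For (b), note that the law of $(Z_{j+m-1})_{j\ge1}$ is the law of $(Z_j)_{j\ge1}$ weighted by $Z_1^{m-1}/(m-1)!$, and that $R=X_1$ at level $1$.

For (c), we have $R=X_m$ and $X_m/\nu_m\to1$. The paths contributing to $r$ have $l_0,l_k\ge1$, and those contributing to $A-1$ have $l_k\ge1$. Put $\epsilon_m^2=\sum_{l\ge1}\ell_l^2$. By \eqref{eq:paths} and \eqref{eq:paths2}, the conditional second moments of the $k$-th coefficients of $r$ and $A-1$ are at most $(k+1)!\,k!$ times $\epsilon_m^2$ and $\epsilon_m/X_m$ respectively. Both tend to $0$ by Lemma \ref{lem:data}. \qed

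\section{Imaginary chaos and Blaschke products}\label{sec:chaos}

Let $(\Phi_n,\Phi_n^*)^\tp=\mathcal M(a_n)\cdots\mathcal M(a_1)(1,1)^\tp$, with $\mathcal M$ as in \eqref{eq:transfer}. These are the Szeg\H{o} polynomials with Verblunsky coefficients $\alpha_{k-1}=-\bar a_k$. The $\alpha_{k-1}$ are independent and rotation invariant, with $|\alpha_{k-1}|^2\sim\Beta(1,k/g)$. This is the model of \cite{KN,CN} at inverse temperature $2/g$. We use the following result.

\begin{theorem}[{\cite[Proposition 3.1]{CN}}]\label{thm:CN}
Almost surely, $\Phi_n^*$ converges locally uniformly in $\D$ to $e^{-F}$, where $F$ is distributed as $\sqrt g\sum_{k\ge1}\mathcal N_kz^k/\sqrt k$.
\end{theorem}

We define $\Gamma$ by $F=i\beta\Gamma_+$. It has the required law, and we let $\mu$ be its imaginary chaos. The function $B_n=\Phi_n/\Phi_n^*$ is a Blaschke product of degree $n$. On the unit circle put
\[
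U^{(n)}=z^{-n}B_n=\overline{\Phi_n^*}/\Phi_n^*,\qquad\text{and let}\quad \rho_n=\prod_{k\le n}(1-|a_k|^2).
\]

\begin{lemma}\label{lem:mart}
For all $k\in\mathbb Z$ and $n\ge1$,
\[
\E[\hat\mu(k)\mid a_1,\dots,a_n]=\frac{\hat U^{(n)}(k)}{\E\rho_n}.
\]
\end{lemma}

\begin{proof}
For $n'>n$, write the second row of $\mathcal M(a_{n'})\cdots\mathcal M(a_{n+1})$ as $(zf_{n'},1)/A_{n'}$. Then
\[
\Phi^*_{n'}=\Phi_n^*\,\frac{1+zB_nf_{n'}}{A_{n'}} .
\]
The function $f_{n'}$ has Schur parameters $\bar a_{n+1},\dots,\bar a_{n'},0,0,\dots$, so it converges locally uniformly to some $f$ with $|f|\le1$. By Theorem \ref{thm:CN}, $A_{n'}$ converges as well, to a function $A$ without zeros, and
\[
e^{F}=\frac{A}{\Phi_n^*\,(1+bf)},\qquad b(z):=zB_n(z).
\]
The pair $(A,f)$ is a function of $(a_k)_{k>n}$. Multiplying all these $a_k$ by the same phase $\lambda$ preserves their law, fixes $A$ and multiplies $f$ by $\bar\lambda$. The average of $(1+\lambda\bar b\bar f)/(1+\bar\lambda bf)$ over $\lambda$ is $1-|bf|^2$. Hence, at $z=te^{i\theta}$,
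\begin{equation}\label{eq:cond}
\E[\mu_t(\theta)\mid a_1,\dots,a_n]=\frac{\overline{\Phi_n^*(z)}}{\Phi_n^*(z)}\Big(\kappa_t+O\big((1-t)^{-g}(1-|b(z)|^2)\big)\Big),
\end{equation}
with a deterministic implied constant, where
\[
\kappa_t=(1-t^2)^{-g}\,\E\Big[\frac{A(z)}{\overline{A(z)}}\,\big(1-|f(z)|^2\big)\Big].
\]
The symmetry $a_k\mapsto e^{ik\varphi}a_k$ shows that $\kappa_t$ does not depend on $\theta$.

Since $b$ is a Blaschke product of degree $n+1$, its Taylor coefficients satisfy $\sum_j|b_j|^2=1$ and $\sum_jj|b_j|^2=n+1$. By Jensen's inequality, the average of $|b(te^{i\theta})|^2$ over $\theta$ is at least $t^{2(n+1)}$. So the error term in \eqref{eq:cond} is $O((1-t)^{1-g})$ in $L^1(d\theta)$, uniformly in the sample. The prefactor has modulus one and tends to $U^{(n)}(e^{i\theta})$ as $t\to1$.

It remains to find the limit of $\kappa_t$. By \eqref{eq:U}, $\hat U^{(n)}(0)=c_*+\rho_n$. The term $c_*$ changes sign with $(a_1,\dots,a_n)$, so $\E\hat U^{(n)}(0)=\E\rho_n$. Averaging \eqref{eq:cond} over $\theta$ and taking expectations gives
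\[
1=\kappa_t\,(\E\rho_n+o(1))+o(1).
\]
Thus $\kappa_t\to1/\E\rho_n$. We conclude by taking Fourier coefficients in \eqref{eq:cond} and letting $t\to1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chaos}]
The zero sequence has state $(1,0,1,0)$. By Lemma \ref{lem:schur}, the state $T_{a_1}\cdots T_{a_n}(1,0,1,0)=(\rho_n,f_n,A_n,r_n)$ belongs to the finite sequence with parameters $a_1,\dots,a_n$. The proof of that lemma shows that
\begin{equation}\label{eq:last}
\frac{A_n}{1+zf_n}=\frac1{\Phi_n^*},\qquad r_n+\frac{\rho_nA_n^2}{1+zf_n}=\sum_{k\ge0}\hat U^{(n)}(k)z^k .
\end{equation}

The variables $-\log(1-|a_k|^2)$ are independent exponentials with means $g/k$. Hence $\nu_n\rho_n$ converges almost surely to a positive limit. Each coefficient of $f_n$ is constant for large $n$. The series $A_n$ converges by Theorem \ref{thm:CN} and the first identity in \eqref{eq:last}.

Finally, $\E\rho_n=\prod_{k\le n}k/(k+g)\sim1/\nu_n$. So Lemma \ref{lem:mart} and the martingale convergence theorem give $\nu_n\hat U^{(n)}(k)\to\hat\mu(k)$ in $L^2$. By the second identity in \eqref{eq:last}, $\nu_nr_n$ converges too. Passing to the limit in \eqref{eq:last} gives the two stated identities.
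\end{proof}

\end{document}
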